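\documentclass{am sart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\title[Polynomial and entire local diffeomorphisms]{Density of polynomial local diffeomorphisms and of entire mappings with Jacobian one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $C^\infty$ local diffeomorphism of $\R^n$, $n\geq2$, is a limit of polynomial mappings whose Jacobian determinant has no zero in $\R^n$, and that a lower bound $J\geq1$ can be kept on the whole space. Thus every self-overlapping immersed ball occurs inside a counterexample to the real Jacobian conjecture. We then prove that every holomorphic mapping with Jacobian one on a convex domain of $\C^n$ is a limit of entire mappings with Jacobian one. Both results include the plane. We also give negative answers to a conjecture on Jacobian operators and to a question on fibrations stated by Braun, Dias and Venato-Santos.
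\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbb K$ be $\R$ or $\C$, and write $J(F)$ for the determinant of the derivative of a mapping $F=(f_1,\ldots,f_n):\mathbb K^n\to\mathbb K^n$. If $J(F)$ has no zeros, $F$ is a local diffeomorphism, and one wants to know how far it can be from being injective. Two further hypotheses dominate the subject: that $F$ is \emph{polynomial}, and that $J(F)$ is \emph{constant}. The Jacobian conjecture says that together they make $F$ invertible. Alp\"oge disproved it for $n\geq3$ in July 2026, see \cite{G}. It remains open for $n=2$.

That the first hypothesis suffices over $\R$ was the \emph{real Jacobian conjecture}, disproved by Pinchuk \cite{P}. Later work produced planar counterexamples of smaller degree \cite{Fe,BGFO}, a surjective one, and one with non-dense image \cite{FJ}. The counterexamples known to us all rest on special polynomial identities, and they give no indication of how large the class of polynomial local diffeomorphisms is.

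For entire mappings the second hypothesis does not suffice either, as $(e^x,ye^{-x})$ shows. Still, such mappings were expected to retain some structure. Consider the operators
\begin{equation}\label{delta}
\Delta_i^F(g)=J(f_1,\ldots,f_{i-1},g,f_{i+1},\ldots,f_n).
\end{equation}
By results of Stein and of Krasi\'nski and Spodzieja, recalled in \cite{BDV}, a complex polynomial mapping with $J(F)=1$ is invertible exactly when $n-1$ of these operators have dense image in the space of entire functions. Conjecture 1.2 of \cite{BDV}, attributed there to Stein for $n=2$, predicts this density for every entire $F$ with $J(F)=1$. In the same paper Braun, Dias and Venato-Santos prove a real semialgebraic version of the criterion, under a hypothesis on the non-properness set.

Behind these conjectures and criteria lies a basic question:
\begin{quote}
Does either hypothesis, imposed on a local diffeomorphism of the whole space, restrict the way in which it can overlap a ball with itself?
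\end{quote}
We show that neither does. Our first main result treats real polynomials. Convergence in the $C^\infty$ topology means uniform convergence of each derivative on compact sets.

\begin{theorem}\label{t:real}
Let $n\geq2$ and let $f:\R^n\to\R^n$ be a $C^\infty$ mapping such that $J(f)$ has no zeros. Then $f$ is a limit, in the $C^\infty$ topology, of polynomial mappings $F$ such that $J(F)$ has no zeros in $\R^n$. If $J(f)\geq1$, these can be chosen with $J(F)\geq1$ on all of $\R^n$.
\end{theorem}

The Weierstrass theorem controls $J(F)$ only on a compact set. When $f$ is not injective, every sufficiently good approximation in Theorem \ref{t:real} is a counterexample to the real Jacobian conjecture. Up to a change of coordinates in the source, the approximation can be made exact.

\begin{corollary}\label{c:ball}
Let $n\geq2$ and let $f$ be a $C^\infty$ local diffeomorphism from a neighborhood of a closed ball $B\subset\R^n$ to $\R^n$. Then $f=F\circ\gamma$ on $B$, for a polynomial local diffeomorphism $F$ of $\R^n$ and a diffeomorphism $\gamma$ of $\R^n$.
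\end{corollary}

If denominators without real zeros are allowed, the same phenomenon holds for every open differential relation that does not depend on the coordinates of the source, see Proposition \ref{p:rational}.

Our second main result treats the constant Jacobian hypothesis.

\begin{theorem}\label{t:entire}
Let $\Omega\subset\C^n$, $n\geq2$, be a convex open set and let $f:\Omega\to\C^n$ be holomorphic with $J(f)=1$. Then $f$ is a limit, uniformly on compact subsets of $\Omega$, of entire mappings $F:\C^n\to\C^n$ with $J(F)=1$.
\end{theorem}

For injective $f$ with Runge image this belongs to the theory of Anders\'en, Lempert, Forstneri\v c and Rosay \cite{A,AL,FR}. Forstneri\v c asked for such a theorem without injectivity, and pointed to the constant Jacobian case for its possible connection with the Jacobian conjecture, see \cite[Problem 2 and the comment after it]{Fo}.

\begin{remark}
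These theorems do not decide the Jacobian conjecture in the plane. They show that it has no room to spare. If $J(F)=1$ is relaxed to $J(F)\geq1$ over $\R$, or if ``polynomial'' is relaxed to ``entire'' over $\C$, then every area preserving immersion of a ball becomes a limit of admissible mappings.
\end{remark}

Theorem \ref{t:real} is proved in Section \ref{s:real}. We start from one polynomial local diffeomorphism with image in a half-space, and show that on a half-space there is complete freedom. The existence of examples with non-dense image, and the idea of composing with a Pinchuk mapping to avoid critical points, are due to Fernandes and Jelonek \cite{FJ}. We give a full construction because we need a lower bound for the Jacobian.

Theorem \ref{t:entire} is proved in Section \ref{s:entire} by showing that approximability is a local property. For holomorphic mappings into manifolds, with no differential constraint, localization theorems were obtained by Kusakabe \cite{K} and recently by An, Du, Guo, Wang and Xie \cite{ADGWX}, who build on \cite{OA}. Our gluing step follows \cite{Fo}, and the use of one complete direction to gain another is inspired by \cite{K}.

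Sections \ref{s:example} and \ref{s:fibr} contain two elementary examples. They disprove Conjecture 1.2 of \cite{BDV} for all $n\geq2$ and answer the closing question of that paper.

\section{Proof of Theorem \ref{t:real}}\label{s:real}

We begin with the Pinchuk mapping, in the form used in \cite{Ca}. Put
$$
t=xy-1,\qquad h=t(xt+1),\qquad v=(xt+1)^2(t^2+y),
$$
and let $\Pi=(p,q):\R^2\to\R^2$ be given by $p=h+v$ and
$$
q=-t^2-6th(h+1)-170vh-91h^2-195vh^2-69h^3-75vh^3-\tfrac{75}4h^4 .
$$
The following identities hold \cite{P,Ca}:
\begin{equation}\label{pin}
(h-t)v=h^2(h+1),\qquad J(\Pi)=t^2+\big(t+v(13+15h)\big)^2+v^2 .
\end{equation}
If $t=0$, then $v=y\neq0$. So $t$ and $v$ have no common zero, and $J(\Pi)>0$.

\begin{lemma}\label{l:pin}
The mapping $\Pi$ omits the origin, and $t$ is bounded on $\{|\Pi|\leq1\}$.
\end{lemma}

\begin{proof}
The first assertion is in \cite{Ca}, and we recall the reason. Let $p=0$, so that $v=-h$. If $h=0$, then $q=-t^2\neq0$. If $h\neq0$, then \eqref{pin} gives $t=h(h+2)$, and so $q=h^2(\frac{197}4h^2+104h+63)>0$.

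Now take a sequence along which $p$ and $q$ are bounded. If $|h|\to\infty$ along a subsequence, then $v=-h+O(1)$, and $t=h^2+O(|h|)$ by \eqref{pin}. This gives $q=\frac{197}4h^4+O(|h|^3)$, a contradiction. So $h$ and $v$ are bounded. Then $q=-t^2+O(1+|t|)$, and $t$ is bounded.
\end{proof}

\begin{proposition}\label{p:half}
For each $n\geq2$ there is a polynomial mapping $G:\R^n\to\R^n$ with positive first component and with $\inf J(G)>0$.
\end{proposition}

\begin{proof}
Taking the product with the identity, we may assume $n=2$. Let
$$
Q(x,y)=\big(x^2+t^2,\ t+\tfrac12y^2t^5\big).
$$
Its first component is positive. The derivation $\frac12J(x^2+t^2,\cdot\,)$ sends $t$ to $x^2$ and $y$ to $x+ty$. Using $xy=t+1$, we get
$$
J(Q)=2(x^2+y^2t^6)+t^4(t+1)(7t+5).
$$
The last term is negative only for $-1<t<-5/7$. There its absolute value is at most $2|t|^3|t+1|=2|x|\,|yt^3|\leq x^2+y^2t^6$. Hence $J(Q)\geq x^2+y^2t^6$.

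Let $Q_1(x,y)=Q(X,y)$ with $X=(1+y^2)x$. If $|Xy|\geq1/2$, then $J(Q_1)\geq(1+y^2)X^2\geq1/4$. Otherwise $|Xy-1|\geq1/2$ and $J(Q_1)\geq X^2+y^2/64$. In both cases
$$
J(Q_1)\geq\tfrac1{64}\min\{1,x^2+y^2\}.
$$
By \eqref{pin} and Lemma \ref{l:pin}, the mapping $E=Q_1\circ\Pi$ satisfies $J(E)>0$ everywhere, and $J(E)\geq1/64$ where $|t|$ is large. In particular there is $C$ such that $J(E)\geq1/64$ whenever both $|x|\geq C$ and $|y|\geq C$.

A positive polynomial on $\R^2$ is bounded below by $c(1+x^2+y^2)^{-k}$ for some $c>0$ and some integer $k\geq0$, see \cite[Proposition 2.6.2]{BCR}. Take such a $k$ for $J(E)$ and put $E_1(x,y)=E(x,Y)$ with $Y=(1+x^2)^ky$. Then
$$
J(E_1)(x,y)=(1+x^2)^kJ(E)(x,Y).
$$
This is at least $c(1+C^2)^{-k}$ if $|Y|\leq C$, and at least $1/64$ if $|x|,|Y|\geq C$. So $J(E_1)$ has a positive lower bound on $\{|x|\geq C\}$. The same computation, with the variables exchanged, shows that $G(x,y)=E_1\big((1+y^2)^lx,y\big)$ has $\inf J(G)>0$ for large $l$.
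\end{proof}

We denote by $B_R$ the closed ball of radius $R$ about the origin, and we set
\begin{equation}\label{phi}
\Phi_N(x)=\lambda(x)\,x,\qquad \lambda(x)=1+\Big(\frac{|x|}{2R}\Big)^{2N}.
\end{equation}
This polynomial mapping tends to the identity on $B_R$, with all derivatives, as $N\to\infty$. Its derivative is symmetric, with eigenvalues $\lambda$, repeated $n-1$ times, and $\lambda+2N(\lambda-1)$. Therefore
\begin{equation}\label{phi2}
\|(D\Phi_N)^{-1}\|\leq\frac1\lambda,\qquad J(\Phi_N)\geq1,\qquad J(\Phi_N)\geq2N\ \text{ for }|x|\geq2R .
\end{equation}

\begin{lemma}\label{l:poly}
Let $H\subset\R^n$ be closed and let $g:\R^n\to\R^n$ be $C^\infty$ with $J(g)>0$ on $H$. Assume that outside a compact set $g$ equals an affine mapping $\Lambda$ with $J(\Lambda)>0$. Then $g$ is a $C^\infty$ limit of polynomial mappings $P$ with $\inf_HJ(P)>0$.
\end{lemma}

\begin{proof}
Fix $k\geq1$ and any $R$ such that $g=\Lambda$ on $\{|x|\geq R\}$. Choose $\kappa>0$ such that $\det(D\Lambda+M)\geq J(\Lambda)/2$ for all matrices with $\|M\|\leq\kappa$. Let $U$ be a polynomial mapping which is $C^k$ close to $g-\Lambda$ on $B_{3R}$. In particular $\|DU\|\leq\kappa$ for $R\leq|x|\leq3R$. Put
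$$
P=\Lambda\circ\Phi_N+U .
$$
Choosing first $U$ and then $N$, we make $P$ as $C^k$ close to $g$ on $B_R$ as we wish. So $J(P)>0$ on the compact set $H\cap B_R$.

Outside $B_R$ we write
$$
DP=\big(D\Lambda+DU\,(D\Phi_N)^{-1}\big)D\Phi_N .
$$
Since $U$ is a fixed polynomial, $\|DU\|/\lambda\to0$ uniformly on $\{|x|\geq3R\}$ as $N\to\infty$. So for large $N$ we have $\|DU\|/\lambda\leq\kappa$ on all of $\{|x|\geq R\}$. By \eqref{phi2}, $J(P)\geq J(\Lambda)/2$ there.
\end{proof}

We shall also use the disc theorem of Palais and Cerf.

\begin{lemma}[Theorem 3.1 in Chapter 8 of \cite{H}]\label{l:disc}
Let $W\subset\R^n$ be open and connected, and let $e_0,e_1:B_R\to W$ be orientation preserving $C^\infty$ embeddings. Then $e_1=\theta\circ e_0$ for a diffeomorphism $\theta$ of $W$ which is the identity outside a compact subset of $W$.
\end{lemma}

\begin{proof}[Proof of Theorem \textnormal{\ref{t:real}}]
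After a reflection of the target we may assume $J(f)>0$. Fix $r>0$. We approximate $f$ on $B_r$.

\emph{We first attach a half-space to the ball.} Let $B=B_{2r}$, let $a\in\partial B$, and let $H$ be the closed half-space with $H\cap B=\{a\}$. Let $\Lambda$ be the first order Taylor polynomial of $f$ at $a$. Take a compactly supported $C^\infty$ function $\beta$ equal to $1$ near $0$, and put
$$
\tilde f(x)=f(x)+\beta\big((x-a)/\varepsilon\big)\big(\Lambda(x)-f(x)\big).
$$
The correction is $O(\varepsilon)$ in the $C^1$ norm. So for small $\varepsilon$ we have $J(\tilde f)>0$, $\tilde f=f$ near $B_r$, and $\tilde f=\Lambda$ on an open neighborhood $V$ of $a$.

The compact set $B\setminus V$ does not meet $H$. Choose a compactly supported $C^\infty$ function $\sigma$ equal to $1$ near $B\setminus V$ and to $0$ near $H$. The mapping $g=\Lambda+\sigma(\tilde f-\Lambda)$ equals $\tilde f$ near $B$. It equals $\Lambda$ near $H$ and outside a compact set. Hence the connected set $B\cup H$ lies in one component $W$ of $\{J(g)>0\}$.

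\emph{We now move the ball into the half-space.} Take $G$ from Proposition \ref{p:half}. Composing it with a rigid motion of the target and a contraction of the source, we may assume that $G(\R^n)\subset H$ and that $G|_B$ is an embedding. We still have $\inf J(G)>0$. Lemma \ref{l:disc} gives a diffeomorphism $\theta$ of $W$ with $\theta\circ G=\id$ on $B$. We extend $\theta$ to $\R^n$ by the identity.

The mapping $g\circ\theta$ has positive Jacobian on $W\supset H$ and equals $\Lambda$ outside a compact set. Let $P$ be an approximation of it given by Lemma \ref{l:poly}, and set $F=P\circ G$. Since $G(\R^n)\subset H$, we have $\inf_{\R^n}J(F)>0$. On $B_r$ the polynomial mapping $F$ approximates $g\circ\theta\circ G=f$, with any given number of derivatives. This proves the first assertion.

\emph{Finally, let $J(f)\geq1$.} Replacing $f$ by $(1+\varepsilon)f$, we may assume $J(f)>1$. Given $R$, the construction above provides an $F$ close to $f$ on $B_{4R}$, with $J(F)>1$ on $B_{4R}$ and $c=\inf J(F)>0$. Consider $F\circ\Phi_N$, which tends to $F$ on $B_R$. If $|x|\leq2R$, then $\Phi_N(x)\in B_{4R}$, and so $J(F\circ\Phi_N)(x)>1$. If $|x|\geq2R$, then $J(F\circ\Phi_N)(x)\geq2Nc$ by \eqref{phi2}. It suffices to take $N$ large.
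\end{proof}

\begin{proof}[Proof of Corollary \textnormal{\ref{c:ball}}]
Compose $f$ with a diffeomorphism of $\R^n$ onto a slightly larger open ball which is the identity near $B$. We may thus assume that $f$ is a local diffeomorphism of $\R^n$. Let $F$ be an approximation from Theorem \ref{t:real}. By the inverse function theorem, $f=F\circ\gamma$ on a fixed neighborhood of $B$, with $\gamma$ as $C^1$ close to the identity as we wish. Multiplying $\gamma-\id$ by a cut-off function equal to $1$ on $B$, we obtain a diffeomorphism of $\R^n$.
\end{proof}

\begin{proposition}\label{p:rational}
Let $n\geq2$ and let $\mathcal R$ be an open set of $k$-jets of mappings $\R^n\to\R^m$, invariant under local diffeomorphisms of the source. Call a mapping a solution if all its $k$-jets lie in $\mathcal R$. Then every $C^\infty$ solution on $\R^n$ is a $C^\infty$ limit of rational solutions on $\R^n$ whose denominators have no real zeros.
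\end{proposition}

\begin{proof}
Let $s$ be a solution and let $r>0$. Compose the mapping of Proposition \ref{p:half} with $X\mapsto(X+e_1)/|X+e_1|^2$, where $e_1=(1,0,\ldots,0)$. We get a rational local diffeomorphism $S:\R^n\to B_1$ with positive denominator. After a linear change in the source, $S|_{B_r}$ is an orientation preserving embedding. By Lemma \ref{l:disc}, $\theta\circ S=\id$ on $B_r$ for a diffeomorphism $\theta$ of $\R^n$. A polynomial $P$ sufficiently close to $s\circ\theta$ on the compact set $B_1$ is a solution there. Then $P\circ S$ is a solution on $\R^n$, and it is close to $s$ on $B_r$.
\end{proof}

This fails for $n=1$, since no rational function $\R\to(0,1)$ is a local diffeomorphism.

\section{Proof of Theorem \ref{t:entire}}\label{s:entire}

We write $z=(z_1,z')$ for the points of $\C^n$. A mapping is \emph{unimodular on} a set if it is holomorphic, with Jacobian one, on a neighborhood of that set. Let $f$ be unimodular on a compact set $K$. We say that $f$ is \emph{extendable from} $K$ if, for every closed ball $L\supset K$, it is a uniform limit on $K$ of mappings unimodular on $L$.

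This property passes to compact subsets of $K$ and to uniform limits. It is also preserved when source and target are subjected to the same complex affine change of coordinates. Our task is to establish it for all convex $K$.

We rely on two known results.

\begin{lemma}[Special case of Theorem 1.1 of \cite{FR}]\label{l:FR}
Let $B\subset\C^n$, $n\geq2$, be an open ball. Let $\phi_s:B\to\C^n$, $s\in[0,1]$, be a smooth family of injective unimodular mappings with Runge images, with $\phi_0$ linear. Then $\phi_1$ is a locally uniform limit of automorphisms of $\C^n$ with Jacobian one.
\end{lemma}

If $f$ is unimodular at $0$, this applies to $\phi_s(z)=(f(sz)-f(0))/s$ on a small ball, because the images are then convex. Hence \emph{a unimodular mapping is extendable from a neighborhood of each point of its domain}.

A pair $(A,B)$ of compact subsets of $\C^n$ will be called a \emph{Cartan pair} if $A\cup B$ is convex and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$.

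\begin{lemma}[Special case of Theorem 4.1 of \cite{Fo}]\label{l:split}
Let $(A,B)$ be a Cartan pair and let $V$ be an open neighborhood of $A\cap B$. There are open neighborhoods $A'$, $B'$, $C'$ of $A$, $B$, $A\cap B$ with the following property. If injective holomorphic mappings $\gamma_\nu:V\to\C^n$ tend uniformly to the identity, then for large $\nu$ there are injective holomorphic mappings $\alpha_\nu:A'\to\C^n$ and $\beta_\nu:B'\to\C^n$, tending uniformly to the identity, with $\gamma_\nu\circ\alpha_\nu=\beta_\nu$ on $C'$.
\end{lemma}

From it we obtain a way of gluing unimodular mappings. No bound is assumed away from the overlap.

\begin{lemma}\label{l:glue}
Let $(A,B)$ be a Cartan pair. Let $a_\nu$ and $b_\nu$ be unimodular on fixed open neighborhoods of $A$ and $B$, respectively. Assume that both sequences converge uniformly to the same mapping on a neighborhood of $A\cap B$. Then for large $\nu$ there are mappings $F_\nu$, unimodular on $L=A\cup B$, such that $F_\nu=a_\nu\circ\eta_\nu$ on $A$, where $\eta_\nu\to\id$ uniformly on $A$.
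\end{lemma}

\begin{proof}
The common limit has Jacobian one. By the inverse function theorem, $a_\nu=b_\nu\circ\gamma_\nu$ on a fixed smaller neighborhood of $A\cap B$, with $\gamma_\nu$ holomorphic, injective and tending to the identity. Take $\alpha_\nu$ and $\beta_\nu$ from Lemma \ref{l:split}.

Let $A^r$, $B^r$, $L^r$ denote open $r$-neighborhoods. For a small fixed $r$ we have $A^r\cap B^r\subset C'$. So for large $\nu$ the mappings $a_\nu\circ\alpha_\nu$ on $A^r$ and $b_\nu\circ\beta_\nu$ on $B^r$ define one holomorphic mapping $H_\nu$ on the convex set $L^r$. Its Jacobian is $J(\alpha_\nu)$ on $A^r$ and $J(\beta_\nu)$ on $B^r$. Hence $J(H_\nu)\to1$ in the Fr\'echet space $\mathcal O(L^r)$.

The operator $\partial/\partial z_1$ is surjective on $\mathcal O(L^r)$. Indeed, integration along the convex fibers of $z\mapsto z'$ gives primitives locally over the projection of $L^r$, and these are patched by solving a Cousin problem on that convex projection. By the open mapping theorem there are $u_\nu\to0$ in $\mathcal O(L^r)$ with $\partial u_\nu/\partial z_1=J(H_\nu)-1$.

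The mappings $\psi_\nu=(z_1+u_\nu,z')$ tend to the identity and satisfy $J(\psi_\nu)=J(H_\nu)$. For large $\nu$ they have inverses on a fixed neighborhood of $L$, which also tend to the identity. We take $F_\nu=H_\nu\circ\psi_\nu^{-1}$ and $\eta_\nu=\alpha_\nu\circ\psi_\nu^{-1}$.
\end{proof}

The next lemma crosses one face of a convex set, assuming only that each complex slice of that face can be handled separately.

\begin{lemma}\label{l:face}
Let $L\subset\C^n$ be compact and convex. Let $D\subset\C$ be either a closed half-plane or a closed disc contained in $z_1(L)$, and put $K=L\cap\{z_1\in D\}$. Let $f$ be unimodular on $K$ and extendable from a neighborhood of each nonempty slice $L\cap\{z_1=\zeta\}$, $\zeta\in\partial D$. Then $f$ is a uniform limit on $K$ of mappings unimodular on $L$.
\end{lemma}

\begin{proof}
For $S\subset\C$ we write $L(S)=L\cap\{z_1\in S\}$. Let $Z=\partial D\cap z_1(L)$. If $Z$ is empty, then $K=L$ or $K=\emptyset$. So we assume that $Z$ is a circle, a segment or a point. By compactness there is $\delta>0$ such that $f$ is unimodular on the closed $2\delta$-neighborhood of $K$, and is extendable from the closed $2\delta$-neighborhood of $L(S)$ for every $S\subset Z$ of diameter less than $\delta$.

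Choose finitely many points $\zeta_j\in Z$ which cut $Z$ into arcs of diameter less than $\delta$. If $Z$ is a circle we take at least three points, and if it is a segment we include its endpoints. Let $\tau_j$ be the outer unit normal of $D$ at $\zeta_j$, and let $\Gamma$ be the union of $D$ and the rays $\{\zeta_j+s\tau_j\ |\ s\geq0\}$. For each of the finitely many components $O$ of $\C\setminus\Gamma$, the set $Z_O=Z\cap\overline O$ has diameter less than $\delta$. Moreover, $\partial O\cap z_1(L)$ is contained in the union of $Z_O$ and of rays issuing from points of $Z_O$.

\emph{We construct a mapping that folds the part of $L$ over each ray back to its starting slice.} Write $L(\{\zeta_j\})=\{\zeta_j\}\times K_j$ and pick $c_j\in K_j$. We choose three positive constants, in this order:
\begin{itemize}
\item $m$ such that $e^{-m}\operatorname{diam}L<\delta/2$;
\item $s_0$ such that $s_0e^{(n-1)m}<\delta/4$, and such that $\dist(z',K_j)<\delta/2$ whenever $(\zeta_j+s\tau_j,z')\in L$ and $0\leq s\leq s_0$;
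\item $\omega$ such that $2e^{(n-1)m}/\omega<\delta/4$.
\end{itemize}
Define continuous mappings $u:\Gamma\to\C$ and $b:\Gamma\to\C^{n-1}$ as follows. Both vanish on $D$. At $\zeta_j+s\tau_j$ we put
$$
u=\begin{cases}ms/s_0,& s\leq s_0,\\ m+i\omega(s-s_0),& s\geq s_0,\end{cases}
\qquad\qquad b=(1-e^{-u})c_j .
$$
For $z\in L(\Gamma)$ let
\begin{equation}\label{psi}
\psi(z)=\Big(\zeta_1+\int_{\zeta_1}^{z_1}e^{(n-1)u(\zeta)}d\zeta,\ \ e^{-u(z_1)}z'+b(z_1)\Big),
\end{equation}
the integral being taken inside $\Gamma$. Then $\psi=\id$ on $K$.

We claim that over the $j$-th ray $\psi$ stays at distance less than $\delta$ from $\{\zeta_j\}\times K_j$. The first component differs from $\zeta_j$ by less than $\delta/2$, by the choice of $s_0$ and $\omega$. The remaining components equal $c_j+e^{-u}(z'-c_j)$. For $s\leq s_0$ this is a real contraction towards a point of the convex set $K_j$, so its distance to $K_j$ is less than $\delta/2$. For $s\geq s_0$ its distance to $c_j$ is less than $\delta/2$, by the choice of $m$. The claim follows.

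The intersection of $\Gamma$ with a large closed disc has connected complement, and $u$, $b$ vanish on its interior. By Mergelyan's theorem they are uniform limits of polynomials there. Inserting such polynomials in \eqref{psi}, we get an entire mapping $\Psi$ as close to $\psi$ on $L(\Gamma)$ as we wish. Its derivative is triangular, and $J(\Psi)=1$. For a good enough approximation, $\Psi$ sends $L(\Gamma)$ into the open $2\delta$-neighborhood of $K$, and each $L(\partial O)$ into the open $2\delta$-neighborhood $N_O$ of $L(Z_O)$.

\emph{We now use a different extension of $f$ over each component $O$.} For $\varepsilon>0$ the sets
$$
A=\{z\in L\ |\ \dist(z_1,\Gamma)\leq2\varepsilon\},\qquad
B=\{z\in L\ |\ \dist(z_1,\Gamma)\geq\varepsilon\}
$$
form a Cartan pair, and $B$ is the disjoint union of the compact sets $B_O=B\cap L(O)$. By compactness we can fix $\varepsilon$ so small that $f\circ\Psi$ is defined near $A$ and $\Psi(A\cap B_O)\subset N_O$ for all $O$.

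By the choice of $\delta$, there are mappings $E_{O,\nu}$, unimodular on a fixed ball containing $\Psi(L)$ in its interior, which tend to $f$ uniformly on $N_O$. Apply Lemma \ref{l:glue} with $a_\nu=f\circ\Psi$ near $A$ and $b_\nu=E_{O,\nu}\circ\Psi$ near $B_O$. We obtain mappings unimodular on $L$ which tend to $f\circ\Psi$ on $K$. Since $\Psi$ can be taken arbitrarily close to the identity on $K$, the lemma is proved.
\end{proof}

For the next step we need the classical entire functions
$$
\chi_N(\zeta)=\int_0^\zeta e^{-\xi^N}d\xi,\qquad N\geq2.
$$

\begin{lemma}\label{l:chi}
For $|\zeta|\leq1$ we have $|\chi_N(\zeta)-\zeta|\leq e/N$. If $M\geq0$ and $\re\zeta^N\geq-M$, then $|\chi_N(\zeta)|\leq1+(e+3e^M)/N$.
\end{lemma}

\begin{proof}
The first estimate follows from $|e^{-\xi^N}-1|\leq e|\xi|^N$ for $|\xi|\leq1$. For the second we may assume $|\zeta|>1$. On the segment from $\zeta_0=\zeta/|\zeta|$ to $\zeta$ we have $|e^{-\xi^N}|\leq e^M$. Therefore
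$$
\int_{\zeta_0}^{\zeta}e^{-\xi^N}d\xi
=\Big[-\frac{e^{-\xi^N}}{N\xi^{N-1}}\Big]_{\zeta_0}^{\zeta}-\frac{N-1}{N}\int_{\zeta_0}^{\zeta}\frac{e^{-\xi^N}}{\xi^N}\,d\xi
$$
has absolute value at most $3e^M/N$.
\end{proof}

We call a bounded open polydisc \emph{good} for $f$ if $f$ is unimodular on it and extendable from each of its compact subsets.

\begin{proposition}\label{p:local}
Let $\Omega=\Omega_1\times\cdots\times\Omega_n=\Omega_1\times\Omega'$ be a bounded open polydisc. If each point of $\Omega_1$ lies in a disc $U\subset\Omega_1$ such that $U\times\Omega'$ is good for $f$, then $\Omega$ is good for $f$.
\end{proposition}

\begin{proof}
We may assume that $\Omega$ is centered at $0$. Let $\Omega^k=\C^k\times\Omega_{k+1}\times\cdots\times\Omega_n$. We prove the following by induction on $k\in\{1,\ldots,n\}$. The case $k=n$ is the proposition.
\begin{quote}
$(*_k)$ If $K\subset L$ are closed polydiscs centered at $0$, with $K\subset\Omega$ and $L\subset\Omega^k$, then $f$ is a uniform limit on $K$ of mappings unimodular on $L$.
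\end{quote}
Write $K_j$ and $L_j$ for the factors. For $k=1$ we enlarge $K$ to $K_1\times L_2\times\cdots\times L_n$ and apply Lemma \ref{l:face} with $D=K_1$.

Assume $(*_k)$ with $k<n$, and let $K\subset\Omega$ and $L\subset\Omega^{k+1}$ be given. Choose $\rho$ strictly between the radii of $K_{k+1}$ and $\Omega_{k+1}$. With $w=(z_{k+1}/\rho)^N$, define
$$
\Psi(z)=\big(e^{w/k}z_1,\ldots,e^{w/k}z_k,\ \rho\,\chi_N(z_{k+1}/\rho),\ z_{k+2},\ldots,z_n\big).
$$
Then $J(\Psi)=e^we^{-w}=1$, and $\Psi\to\id$ uniformly on $K$ as $N\to\infty$.

Let $U\ni0$ be a disc as in the hypothesis. Choose $M>0$, independent of $N$, such that
$$
e^{-M/k}(L_1\times\cdots\times L_k)\subset U\times\Omega_2\times\cdots\times\Omega_k ,
$$
and consider the Cartan pair
$$
A=L\cap\{\re w\geq-M-1\},\qquad B=L\cap\{\re w\leq-M\}.
$$
For large $N$, Lemma \ref{l:chi} shows that the $(k+1)$-th component of $\Psi$ sends $A$ into $\Omega_{k+1}$. So for large $N$ we have
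$$
K\subset A,\qquad\Psi(K)\subset\Omega,\qquad\Psi(A)\subset\Omega^k,\qquad\Psi(A\cap B)\subset U\times\Omega'.
$$

Fix such an $N$. By $(*_k)$ there are mappings $g_\nu$, unimodular on a fixed neighborhood of $\Psi(A)$, which tend to $f$ uniformly near $\Psi(K)\cup\Psi(A\cap B)$. Since $U\times\Omega'$ is good, there are mappings $E_\nu$, unimodular on a fixed neighborhood of $\Psi(B)$, which tend to $f$ uniformly near $\Psi(A\cap B)$. Lemma \ref{l:glue}, applied to $g_\nu\circ\Psi$ and $E_\nu\circ\Psi$, gives mappings unimodular on $L$ which tend to $f\circ\Psi$ on $K$. Letting $N\to\infty$, we get $(*_{k+1})$.
\end{proof}

\begin{corollary}\label{c:polydisc}
A mapping $f$ unimodular on a closed polydisc $K=K_1\times\cdots\times K_n$ is extendable from $K$.
\end{corollary}

\begin{proof}
We show by induction on $k$ that, for every $a\in K_{k+1}\times\cdots\times K_n$, the set $K_1\times\cdots\times K_k\times\{a\}$ lies in a good polydisc. The case $k=0$ was noted after Lemma \ref{l:FR}.

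Let $k\geq1$. For each $b\in K_k$ there is a good polydisc containing $K_1\times\cdots\times K_{k-1}\times\{b\}\times\{a\}$. The $k$-th factors of finitely many of them cover $K_k$, and hence cover an open disc $\Omega_k\supset K_k$. For $j\neq k$, choose an open disc $\Omega_j$ contained in the $j$-th factors of all these finitely many polydiscs, and containing $K_j$ if $j<k$ and $a_j$ if $j>k$. Proposition \ref{p:local}, applied in the $k$-th variable, shows that $\Omega_1\times\cdots\times\Omega_n$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \textnormal{\ref{t:entire}}]
We prove the following by induction on $k\in\{0,\ldots,n\}$.
\begin{quote}
$(**_k)$ If $Q\subset\C^k$ is compact and convex and $W\subset\C^{n-k}$ is a closed polydisc, then every mapping unimodular on $Q\times W$ is extendable from $Q\times W$.
\end{quote}
The case $k=0$ is Corollary \ref{c:polydisc}. Assume $(**_{k-1})$. Since $Q$ can be slightly enlarged, it suffices to treat the case where $Q$ is the intersection of a closed polydisc with finitely many closed real half-spaces. We argue by a second induction, on the number of half-spaces. If there are none, Corollary \ref{c:polydisc} applies again.

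Otherwise write $Q=Q^+\cap\{\re\ell\leq c\}$, where $\ell\neq0$ is a complex linear form on $\C^k$ and $Q^+$ involves one half-space less. Let $f$ be unimodular on $Q\times W$. Take linear coordinates on $\C^k$ in which $\ell$ is the last coordinate. Each nonempty slice $(Q^+\cap\{\ell=\zeta\})\times W$ with $\re\zeta=c$ has arbitrarily small neighborhoods $Q'\times W'$, where $Q'\subset\C^{k-1}$ is compact and convex and $W'$ is a closed polydisc. By $(**_{k-1})$, $f$ is extendable from a neighborhood of each such slice.

Lemma \ref{l:face}, with $\ell$ in the role of $z_1$, now shows that $f$ is a uniform limit on $Q\times W$ of mappings unimodular on $Q^+\times W$. These are extendable from $Q^+\times W$ by the second induction. So $f$ is extendable from $Q\times W$, and $(**_k)$ is proved.

Finally, let $f$ be as in the theorem, let $L_0\subset\Omega$ be compact and convex, and let $\varepsilon>0$. Take closed balls $L_1\subset L_2\subset\cdots$ which contain $L_0$ and exhaust $\C^n$. Starting from $F_0=f$, use $(**_n)$ to choose $F_j$ unimodular on $L_j$ with $|F_j-F_{j-1}|<2^{-j}\varepsilon$ on $L_{j-1}$. The limit $F$ is entire, $J(F)=1$, and $|F-f|<\varepsilon$ on $L_0$.
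\end{proof}

\section{An entire counterexample}\label{s:example}

Theorem \ref{t:entire} suggests that the operators \eqref{delta} of an entire mapping with $J(F)=1$ need not have dense image, since density can be obstructed on a compact set. For $n\geq3$ the failure of density already follows from Alp\"oge's mapping and the criterion recalled in the introduction. The example below also covers $n=2$. It is elementary and may have been noticed before.

\begin{example}
Let $u=e^x$, $v=ye^{-x}$ and
$$
F(x,y)=(f_1,f_2)=(u-v^2,\ v+u-v^2).
$$
Then $J(F)=1$, and so $dg=\Delta_1^F(g)\,df_1+\Delta_2^F(g)\,df_2$ for every entire $g$. If $\sigma$ is a closed curve in a fiber of $f_1$, the continuous functional $\varphi\mapsto\int_\sigma\varphi\,df_2$ therefore vanishes on the image of $\Delta_2^F$.

The fiber $f_1=-1$ is the curve $e^x=v^2-1$, and on it $df_2=dv$. A loop in the $v$-plane with winding numbers $1$ about $1$ and $-1$ about $-1$ lifts to a closed curve $\sigma$ in this fiber. We have
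$$
\int_\sigma(v+1)e^{-x}\,df_2=\int\frac{dv}{v-1}=2\pi i .
$$
So the image of $\Delta_2^F$ is not dense. For $\Delta_1^F$ we use the fiber $f_2=0$, where $e^x=v^2-v$ and $df_1=-dv$. A loop with winding numbers $1$ about $1$ and $-1$ about $0$ gives $\int ve^{-x}\,df_1=-2\pi i$.

The same functionals work for the product of $F$ with the identity of $\C^{n-2}$. Hence Conjecture 1.2 of \cite{BDV} is false for every $n\geq2$.
\end{example}

\section{Fibrations and global injectivity}\label{s:fibr}

For $F:\R^n\to\R^n$, let $F_i:\R^n\to\R^{n-1}$ be obtained by deleting the $i$-th component. By \cite[Theorem 4.2]{BDV}, a semialgebraic local homeomorphism is injective as soon as one $F_i$ is a locally trivial fibration over its image. That paper ends by asking whether $n-1$ such indices suffice without the semialgebraic hypothesis. For $n\geq3$, not even all $n$ indices suffice.

\begin{example}
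Let $n\geq3$, and define a real analytic mapping $F$ by
$$
f_1=e^{x_1}\cos x_2,\qquad f_2=e^{x_1}\sin x_2,\qquad f_j=x_j\quad(2<j<n),
$$
$$
f_n=\tfrac12e^{x_1}\tanh x_n-f_1-\cdots-f_{n-1}.
$$
On the target put $\ell=X_1+\cdots+X_n$ and $r=(X_1^2+X_2^2)^{1/2}$. In the linear coordinates $(X_1,\ldots,X_{n-1},\ell)$ one sees that $J(F)$ has no zeros and that $F$ is an infinite cyclic covering of $T=\{|\ell|<r/2\}$.

Fix $i$ and let $Y$ denote the coordinates other than $X_i$. For fixed $Y$, the functions $\ell\pm r/2$ increase in $X_i$ at rate at least $1/2$. So each has exactly one zero, depending continuously on $Y$. Thus $T=\{\alpha(Y)<X_i<\beta(Y)\}$ with $\alpha$ and $\beta$ continuous, and $F_i(\R^n)=\{\alpha<\beta\}$. The part of $T$ over an open ball $V\subset F_i(\R^n)$ is homeomorphic over $V$ to $\R\times V$. It is simply connected, so $F_i^{-1}(V)$ is homeomorphic over $V$ to $\Z\times\R\times V$. Hence every $F_i$ is a locally trivial fibration over its image, although $F$ is not injective.
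\end{example}

Theorems \ref{t:real} and \ref{t:entire} each keep one of the two hypotheses of the Jacobian conjecture. We have not been able to keep both, and we leave this as an open problem:
\begin{quote}
Let $n\geq3$. Is every entire mapping $F:\C^n\to\C^n$ with $J(F)=1$ a locally uniform limit of polynomial mappings of $\C^n$ with Jacobian one?
\end{quote}
By Theorem \ref{t:entire}, a positive answer would extend to all holomorphic mappings with Jacobian one on convex domains.

\begin{thebibliography}{99}

\bibitem{ADGWX} S. An, Y.-H. Du, B. Guo, P.-C. Wang and S.-Y. Xie, \emph{Local characterizations of Oka manifolds}, arXiv:2610.10475.

\bibitem{A} E. Anders\'en, \emph{Volume-preserving automorphisms of $\C^n$}, Complex Variables Theory Appl. \textbf{14} (1990), 223--235.

\bibitem{AL} E. Anders\'en and L. Lempert, \emph{On the group of holomorphic automorphisms of $\C^n$}, Invent. Math. \textbf{110} (1992), 371--388.

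\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{BDV} F. Braun, L. R. G. Dias and J. Venato-Santos, \emph{Surjectivity of linear operators and semialgebraic global diffeomorphisms}, arXiv:2110.01051.

\bibitem{BGFO} F. Braun, J. Gwo\'zdziewicz, F. Fernandes and B. Or\'efice-Okamoto, \emph{A sharp degree bound in the real Jacobian conjecture}, arXiv:2605.12302.

\bibitem{Ca} L. A. Campbell, \emph{The asymptotic variety of a Pinchuk map as a polynomial curve}, Appl. Math. Lett. \textbf{24} (2011), 62--65.

\bibitem{Fe} F. Fernandes, \emph{A new class of non-injective polynomial local diffeomorphisms on the plane}, J. Math. Anal. Appl. \textbf{507} (2022).

\bibitem{FJ} F. Fernandes and Z. Jelonek, \emph{The Pinchuk example revisited}, C. R. Math. Acad. Sci. Paris \textbf{362} (2024).

\bibitem{Fo} F. Forstneri\v c, \emph{Noncritical holomorphic functions on Stein manifolds}, Acta Math. \textbf{191} (2003), 143--189.

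\bibitem{FR} F. Forstneri\v c and J.-P. Rosay, \emph{Approximation of biholomorphic mappings by automorphisms of $\C^n$}, Invent. Math. \textbf{112} (1993), 323--349; erratum, \textbf{118} (1994), 573--574.

\bibitem{G} S. Gao, \emph{Counterexamples to the Jacobian conjecture in dimensions greater than two}, arXiv:2608.00222.

\bibitem{H} M. W. Hirsch, \emph{Differential topology}, Springer, 1976.

\bibitem{K} Y. Kusakabe, \emph{Elliptic characterization and localization of Oka manifolds}, Indiana Univ. Math. J. \textbf{70} (2021), 1039--1054.

\bibitem{OA} OpenAI, \emph{Every complex K3 surface is Oka}, preprint, 2026, github.com/openai/math.

\bibitem{P} S. Pinchuk, \emph{A counterexample to the strong real Jacobian conjecture}, Math. Z. \textbf{217} (1994), 1--4.

\end{thebibliography}

\end{document}
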